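\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.2cm]{geometry}
\usepackage{amsfonts,amssymb,amstext}
\usepackage{enumerate}
\usepackage{titlesec}
\titleformat{\section}{\filcenter\bfseries\large}{\thesection{.}}{0.2cm}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection{.}}{0.15cm}{}[.]

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}

\thispagestyle{empty}

\begin{center}
{\bf\LARGE No complete hypersurface in a ball is a\\[1mm] level set of a bounded function}
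\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.8cm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm} We find the least possible growth of solutions to the Yang and Calabi--Yau problems in the unit ball. A complete proper minimal submanifold whose volume in the ball of radius $r$ is at most $e^{\varphi(r)}$ exists if and only if $\int^1\sqrt{\varphi(r)/(1-r)}\,dr=\infty$. The same threshold holds for embedded complex hypersurfaces, for complex curves with any prescribed bordered complex structure, and for minimal discs in $\R^3$. In particular, no level set of a bounded holomorphic function on the ball is complete. This answers a question of Alarc\'on.

\vspace*{0.1cm}

\noindent{\bf Keywords}\hspace*{0.1cm} Yang problem, Calabi--Yau problem, complete submanifolds, volume growth.

\vspace*{0.1cm}

\noindent{\bf MSC (2020):}\hspace*{0.1cm} 32H02, 32A60, 32B15, 53A10, 53C42.}
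\end{quote}

\section{Introduction}\label{sec:intro}

In 1977 Yang \cite{Yang} asked whether a bounded complex submanifold of $\C^n$ can be complete. (An immersed submanifold, or a subvariety, is {\em complete} when each of its divergent paths has infinite Euclidean length.) Jones \cite{Jones} gave the first examples. The corresponding question for minimal surfaces in $\R^3$, the Calabi--Yau problem, was answered by Nadirashvili \cite{Nad}. Mart\'in and Morales \cite{MM} made his discs proper in a ball.

The examples have since become very flexible. Complete proper complex curves in the unit ball $\B^2\subset\C^2$ can have any topology \cite{AL1}, and they can be embedded \cite{AL2}. Alarc\'on and Forstneri\v c \cite{AF} realized every bordered Riemann surface as a complete proper curve, immersed in $\B^2$ and embedded in $\B^3$. Globevnik \cite{Glo} settled the problem in all dimensions by constructing a holomorphic function on $\B^n$ all of whose level sets are complete; see also \cite{AGL,A1}.

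These results do not say how large such objects have to be. Globevnik's function is unbounded by design, and Alarc\'on \cite[Problem 3]{A2} asked whether a {\em bounded} holomorphic function on $\B^n$ can have all its level sets complete. We show that not even one of them can be.

\begin{theorem}\label{th:bounded}
Let $f$ be a nonconstant bounded holomorphic function on $\B^n$, $n\ge2$. Every point of $\B^n$ can be joined to the boundary sphere by a path of finite length on which $f$ is constant.
\end{theorem}

Boundedness misses the true threshold by two exponentials, and the main purpose of this paper is to locate that threshold exactly. For a submanifold or subvariety of the unit ball, let $V(r)$ be the volume of its part in the closed ball of radius $r$; immersed submanifolds are counted with multiplicity. A {\em growth function} is a nondecreasing function $\varphi$ on $[0,1)$ with $\varphi(r)\ge(1-r)^{-1/2}$. This lower bound is a harmless normalization, since adding $(1-r)^{-1/2}$ to $\varphi$ does not affect condition (a) below.

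\begin{theorem}\label{th:main}
For a growth function $\varphi$ the following are equivalent. All inequalities are required for $r$ and $|z|$ close to $1$, and level sets are understood to be nonempty.
\begin{enumerate}[\rm (a)]
\item $\displaystyle\int_0^1\sqrt{\frac{\varphi(r)}{1-r}}\,dr=\infty$.
\item The unit ball of some Euclidean space contains a complete, properly immersed minimal submanifold of positive dimension with $\log V(r)\le\varphi(r)$.
\item For some $n\ge2$, some nonconstant holomorphic function $f$ on $\B^n$ with $|f(z)|\le\exp\exp\varphi(|z|)$ has a complete level set.
\item For every $n\ge2$ there is a nonconstant holomorphic function $f$ on $\B^n$ with $|f(z)|\le\exp\exp\varphi(|z|)$, each of whose level sets is complete and satisfies $\log V(r)\le\varphi(r)$.
\item Every bordered Riemann surface admits a complete proper holomorphic immersion into $\B^2$, and a complete proper holomorphic embedding into $\B^3$, with $\log V(r)\le\varphi(r)$.
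\item The disc admits a complete proper conformal minimal immersion into the unit ball of $\R^3$ with $\log V(r)\le\varphi(r)$.
\end{enumerate}
\end{theorem}

For example, the growth
\[
\log V(r)\le\frac{1}{(1-r)\,|\log(1-r)|^{a}}
\]
is compatible with completeness if and only if $a\le2$. The threshold does not depend on the dimension or codimension: a regular level set in (d), followed by a linear inclusion $\B^{k+1}\subset\B^n$, gives a complete closed $k$-dimensional complex submanifold of $\B^n$ for any $1\le k<n$. Parts (d), (e) and (f) give the existence theorems of Globevnik, of Alarc\'on and Forstneri\v c, and of Mart\'in and Morales in the ball with optimal growth. Our proofs do not use those theorems.

The closest earlier obstructions that we know of are intrinsic. By work of Karp \cite{Karp}, Grigor'yan \cite{Gri}, and Pigola, Rigoli and Setti \cite{PRS}, the geodesic balls of radius $R$ in a complete bounded minimal submanifold cannot have volume $e^{O(R^2)}$. This gives no rate for $V(r)$, because the intrinsic distance to the sphere of radius $r$ may tend to infinity arbitrarily slowly. Our Main Lemma is local near the sphere. It says that from depth $h$ one can reach depth $h/2$ along a path of length about $\sqrt{h\log V}$. The heuristic is that Brownian motion makes this trip in time $O(h)$, and that Gaussian bounds such as Takeda's \cite{Tak} limit how far it travels. The proof is a single integration by parts with an exponential weight.

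The constructions in \cite{Nad,MM,AF,Glo} use Runge's theorem, or a Riemann--Hilbert problem of unspecified high frequency, and give no control of growth. To reach the threshold, each step may increase the degree only by a {\em fixed factor}. For (d) we write down a sum of exponentials adapted to the tangent labyrinths of Alarc\'on, Globevnik and L\'opez \cite{AGL}. For (e) and (f) we keep the Pythagorean principle of \cite{Nad,AL1,AF}: a step of size $\eps$ orthogonal to the position vector gains length $\eps$ and costs only $\eps^2$. In (e) it is carried out exactly by a weighted Rudin--Shapiro recursion (cf.\ \cite{Rud1,Fou}). In (f) it is carried out on spinors, as in \cite{AF2}, with an amplitude that corrects the accumulated errors.

The obstruction is not special to the ball.

\begin{corollary}\label{cor:spsc}
In a bounded strongly pseudoconvex domain $\Omega\subset\C^n$, $n\ge2$, with smooth boundary, no complete hypersurface is the zero set of a function of the Nevanlinna class. In particular this applies to the Hardy classes $H^p$, $0<p\le\infty$.
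\end{corollary}

\begin{proof}
Let $\rho$ be a strongly plurisubharmonic defining function of $\Omega$, multiplied by a large constant. The zero set $Z$ satisfies the Blaschke condition $\int_Z|\rho|\,d\Vol<\infty$ (see \cite{Sko}). Hence $\Vol(Z\cap\{\rho\le-h\})=O(1/h)$, and Theorem \ref{th:distance} below gives a divergent path of finite length in $Z$.
\end{proof}

Some convexity is needed for a volume obstruction. Jones' complete disc in $\C^3$ is the graph of two bounded functions, so it is proper in a polydisc and its area grows only polynomially. Our method therefore leaves the following question open.

\begin{question}
Can a level set of a bounded holomorphic function on the bidisc be complete?
\end{question}

Bordered Riemann surfaces are known to be complete proper minimal surfaces in the ball of $\R^3$ \cite{ADFL}, but we prove (f) only for the disc.

\begin{question}
Does (f) hold for every bordered Riemann surface?
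\end{question}

We also do not settle two problems raised in \cite{AF}: whether every bordered Riemann surface embeds in $\C^2$, and whether $\B^n$ has a complete proper embedding in $\B^{n+1}$ for $n\ge2$.

Sec.\ \ref{sec:preli} contains the elementary tools. The Main Lemma is proved in Sec.\ \ref{sec:main}, together with Theorem \ref{th:bounded} and the necessity of (a). Statements (d), (e) and (f) are derived from (a) in Secs.\ \ref{sec:hyper}, \ref{sec:curves} and \ref{sec:minimal}. Since (d) implies (c), and each of (d), (e), (f) implies (b), this proves Theorem \ref{th:main}.

\section{Preliminaries}\label{sec:preli}

We write $\D$ for the unit disc, $\T$ for its boundary, and $r_i=1-2^{-i}$. The letters $C$ and $c$ denote positive constants which may change from line to line. A {\em bordered Riemann surface} $\Rc$ is the interior of a compact connected Riemann surface $\overline\Rc$ with nonempty smooth boundary. An {\em inner function} on $\Rc$ is a nonconstant holomorphic function $u$ on $\overline\Rc$ with $|u|=1$ on $b\Rc$. By Hopf's lemma, $du\ne0$ on $b\Rc$ and $1-|u|$ is comparable to the distance to $b\Rc$.

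\begin{definition}
A {\em minimal map} is a map $X\colon M\to\R^N$ from a connected manifold of real dimension $m\ge1$ which is either a minimal immersion, or a holomorphic map that is an immersion at some point. We denote by $M_0$ the dense open set where $X$ is an immersion.
\end{definition}

Lengths and volumes in $M$ are those induced by $X$, and so are the operators $\nabla$ and $\Delta$ on $M_0$. Functions on $\R^N$ are regarded as functions on $M$. For every $x_0\in\R^N$ we have $\Delta|X-x_0|^2=2m$. If $g$ is smooth near $X(M)$ and $\psi$ is a Lipschitz function with compact support in $M$, then
\begin{equation}\label{eq:green}
\int_M\big(\psi\,\Delta g+\langle\nabla\psi,\nabla g\rangle\big)\,d\Vol=0.
\end{equation}
In the holomorphic case this is Stokes' theorem for the form $\psi\,d^cg\wedge\omega^{m/2-1}$, where $\omega$ is the pullback of the K\"ahler form.

\subsection{Level sets}
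Let $f$ be nonconstant and holomorphic on $\B^n$, and put $\|f\|_r=\max_{|z|\le r}|f(z)|$. By resolution of singularities \cite{BM}, each irreducible component of a level set $\{f=a\}$ is the image of a proper, generically injective minimal map into $\B^n$. By the Poincar\'e--Lelong formula, the derivative of the mean of $\log|f-a|$ over the sphere of radius $t$ is at least $c_nt^{1-2n}V(t)$. Hence the level set satisfies
\begin{equation}\label{eq:jensen}
V(r)\le C\,\frac{1+\log^+\|f\|_{r'}}{r'-r},\qquad \tfrac12\le r<r'<1,
\end{equation}
where $C$ depends on $f$ and $a$.

\subsection{Two sequences}
The next lemma is the only place where the constructions use condition (a).

\begin{lemma}\label{lem:seq}
Let $\varphi$ be a growth function satisfying {\rm (a)}, and put $\theta=20/21$.
\begin{enumerate}[\rm (i)]
\item There are positive integers $\nu_i$, $i\ge1$, such that $\sum_i\sqrt{2^{-i}\nu_i}=\infty$ and the sums $K_i=\nu_1+\dots+\nu_i$ satisfy $K_{i+\ell}=o(\varphi(r_i))$ as $i\to\infty$, for every fixed $\ell\ge0$.
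\item There are numbers $\eps_k>0$, $k\ge1$, with $\theta\le\eps_{k+1}/\eps_k\le\theta^{-1}$ and $\sum_k\eps_k=\infty$, whose tails $d_k=\sum_{j>k}\eps_j^2$ satisfy
\[
d_0\le10^{-4},\qquad \eps_k^2\le d_{k-1}/10,\qquad d_{k_i}\le2^{-i}\ \text{ for }\ k_i=K_i+15i.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\varphi$ is monotone, (a) gives $\sum_i\sqrt{2^{-i}\varphi(r_i)}=\infty$. Put $\mu_1=\varphi(r_1)$ and $\mu_j=\varphi(r_j)-\varphi(r_{j-1})$ for $j\geq2$. From $\sqrt{\varphi(r_i)}\le\sum_{j\le i}\sqrt{\mu_j}$ we get $\sum_j\sqrt{2^{-j}\mu_j}=\infty$. Split the positive integers into consecutive finite blocks $I_1,I_2,\dots$ such that the part of this series over $I_l$ is at least $2^l$. Set $\nu_{j+l}=1+\lfloor2^{-l}\mu_j\rfloor$ for $j\in I_l$, and $\nu_i=1$ for the remaining indices.

Each block contributes at least $1$ to $\sum_i\sqrt{2^{-i}\nu_i}$. For every $\ell$ we have $K_{i+\ell}\le i+C_\ell+2^{-\ell}\varphi(r_i)$. Since $\varphi(r_i)\ge2^{i/2}$ and $K_{i+\ell}$ increases with $\ell$, this proves (i).

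For (ii), put $K_0=0$ and $\eta_j=\sqrt{2^{-i}/\nu_i}$ for $K_{i-1}<j\le K_i$. Then $\sum_j\eta_j=\infty$ and $\sum_{j>K_i}\eta_j^2=2^{-i}$. Let $\eps_k=c\sum_j\theta^{|k-j|}\eta_j$. The bounds on $\eps_{k+1}/\eps_k$ and the divergence of $\sum\eps_k$ are clear, and $d_{k-1}\ge\eps_k^2/(1-\theta^2)>10\eps_k^2$. By the Cauchy--Schwarz inequality, $\eps_k^2\le41c^2\sum_j\theta^{|k-j|}\eta_j^2$. As $\theta^{15}<1/2$, this gives $d_0\le Cc^2$ and $d_{k_i}\le Cc^22^{-i}$. It remains to take $c$ small.
\end{proof}

\subsection{Lacunary series}
Given a large integer $Q$, put
\[
N_k=Q^k,\qquad A_k=\{z\in\D\colon 1-2/N_k\le|z|\le1-1/N_k\}.
\]
We identify trigonometric polynomials on $\T$ with Laurent polynomials in $z=e^{it}$. A dot over a function on $\T$ denotes $d/dt$. If $\tau$ has degree at most $N$, then $\max_\T|\dot\tau|\le N\max_\T|\tau|$ by Bernstein's inequality, and $|\tau(z)|\le|z|^{-N}\max_\T|\tau|$ for $0<|z|\le1$ by the maximum principle.

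\begin{lemma}\label{lem:dom}
Given $B\ge1$, the following holds for all large $Q$. Let $\tau_k$, $k\ge1$, be $\C^2$-valued trigonometric polynomials of degree at most $N_k/2$ with $\frac12\le|\tau_k|\le2$ and $|\dot\tau_k|\le BN_k/Q$ on $\T$. Let $b_k>0$ satisfy $\sqrt Q/2\le b_{k+1}/b_k\le3Q$, and put $T_k=b_kz^{N_k}\tau_k$. Then
\[
|T_k|\le2b_k\ \text{ and }\ \sum_{j\ne k}|T_j|\le\frac{b_k}{1000}\quad\text{for }|z|\le1-\frac1{N_k},\qquad |T_k|\ge\frac{b_k}{50}\quad\text{on }A_k.
\]
\end{lemma}

\begin{proof}
We have $|T_j|\le2b_j|z|^{N_j/2}$ on $\overline\D$. So for $|z|\le1-1/N_k$,
\[
\sum_{j\ne k}|T_j|\le2b_k\sum_{i\ge1}\Big((2/\sqrt Q)^i+(3Q)^ie^{-Q^i/2}\Big),
\]
and the last sum tends to $0$ as $Q\to\infty$. On $A_k$ we have $|z|^{N_k}\ge e^{-3}$. There also $|\tau_k(z)-\tau_k(z/|z|)|\le CB/Q$, because $|d\tau_k/dz|\le CBN_k/Q$ for $1-2/N_k\le|z|\le1$.
\end{proof}

In the next two lemmas, $\eps_k$, $d_k$ and $k_i$ are as in Lemma \ref{lem:seq}, and $Q\ge8$ is fixed. Constants may depend on $Q$.

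\begin{lemma}\label{lem:depth}
Let $X_l$ be vector-valued harmonic maps, smooth on $\overline\D$, which converge locally uniformly on $\D$ to $X$. Assume that $1-2d_l\le|X_l|^2\le1$ on $\T$, and that $|\nabla X_l|\le C\eps_kN_k$ on $\{|z|\le1-1/N_k\}$ for all $k,l\ge1$. Then $|X|\le1$, and
\[
1-|X(z)|^2\le C'd_{k-1}\qquad\text{for }|z|\ge1-1/N_k,\ k\ge1.
\]
\end{lemma}

\begin{proof}
We have $\Delta|X_l|^2=2|\nabla X_l|^2$. The mean over $\{|w|=t\}$ of the Green function of $\D$ with pole $z$ is $-\log\max\{|z|,t\}$. Hence, for $|z|\ge1-1/N_k$,
\begin{align*}
1-|X_l(z)|^2&\le2d_l+C\sum_{j\ge1}\eps_j^2N_j^2\int_{1-1/N_{j-1}}^{1-1/N_j}\log\frac1{\max\{|z|,t\}}\,dt\\
&\le2d_l+C\sum_{j\ge1}\eps_j^2\min\{1,Q^{j-k}\}.
\end{align*}
The terms with $j<k$ add up to $O(\eps_k^2)$, since $\eps_j\le\theta^{j-k}\eps_k$. The others add up to $d_{k-1}$. Now let $l\to\infty$.
\end{proof}

\begin{lemma}\label{lem:crit}
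Let $u$ be an inner function on a bordered Riemann surface $\Rc$, and let $X$ be a conformal harmonic immersion of $\Rc$ into the open unit ball of a Euclidean space. Assume that for all large $k$,
\begin{equation}\label{eq:crit}
1-|X|\le Cd_{k-1}\ \text{ on }\{|u|\ge1-1/N_k\},\qquad |dX|\ge c\,\eps_kN_k|du|\ \text{ on }u^{-1}(A_k).
\end{equation}
Then $X$ is complete and proper, and $\log V(r)=o(\varphi(r))$ as $r\to1$.
\end{lemma}

\begin{proof}
Properness follows from $d_k\to0$. A divergent path crosses $u^{-1}(A_k)$ for all large $k$, and each crossing has length at least $c\,\eps_k$. So $X$ is complete.

Choose $\ell$ with $C2^{-\ell}<1/2$. Let $r_i\le r\le r_{i+1}$ with $i$ large, and put $k=k_{i+\ell}+1$. Then $Cd_{k-1}<1-r$, so $\{|X|\le r\}\subset\{|u|<1-1/N_k\}$. On the latter set the gradient of the bounded harmonic map $X$ is $O(N_k)$. Therefore $\log V(r)=O(k)=o(\varphi(r_i))$.
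\end{proof}

\section{The Main Lemma}\label{sec:main}

Throughout this section, $\Omega\subset\R^N$ is a bounded domain, and $\rho$ is a smooth function near $\overline\Omega$ which is negative on $\Omega$ and vanishes on $b\Omega$. We consider a proper minimal map $X\colon M\to\Omega$ of dimension $m$ such that
\begin{equation}\label{eq:sub}
\Delta\rho\ge1\quad\text{on }M_0.
\end{equation}
For the unit ball one can always take $\rho=(|x|^2-1)/2m$. If $X$ is holomorphic, a large multiple of any strongly plurisubharmonic defining function will do. For $h>0$ put
\[
W(h)=\Vol\{p\in M\colon\rho(p)\le-h\},\qquad \kappa(h)=\log\big(e+h^{-m-1}W(h)\big).
\]
These are finite and nonincreasing in $h$.

\begin{lemma}\label{lem:main}
There is a constant $C$, depending only on $m$ and $\rho$, with the following property. Let $0<h\le\max_{\overline\Omega}|\rho|$, and let $p\in M_0$ satisfy $\rho(p)>-2h$. Then $p$ can be joined to a point $q\in M_0$ with $\rho(q)>-h$ by a path of length at most $C\sqrt{h\,\kappa(h)}$.
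\end{lemma}

The lemma says that if every way out from $p$ is long, then the volume must be exponentially large in the square of that length. We first bound from below the volume of a small intrinsic ball at $p$. We then compare this volume with $W(h)$ by a weighted form of \eqref{eq:green}, and finally we optimize the weight.

\smallskip\noindent{\bf Proof of Lemma \ref{lem:main}.}
Let $\delta(q)$ be the infimum of the lengths of paths from $p$ to $q$. This function is locally Lipschitz on $M$, and $|\nabla\delta|\le1$ almost everywhere. By \eqref{eq:green} and \eqref{eq:sub}, $M$ is not compact. So the open set $\{\rho>-h\}$ is nonempty; let $L$ be the infimum of $\delta$ over it. Since $M_0$ is dense, it suffices to prove that $L\le C\sqrt{h\kappa(h)}$.

Put $\Lambda=\max_{\overline\Omega}|d\rho|$ and $t_0=h/\Lambda$. We may assume that $L>t_0$, since $t_0\le C\sqrt h$. The set $\{\delta<L\}$ lies in the compact set $\{\rho\le-h\}$, so its volume is at most $W(h)$.

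\subsection{The volume of a small ball}
This is the usual monotonicity argument. Let $\chi$ be a smooth nonincreasing function which equals $1$ near $0$ and vanishes on $[1,\infty)$. For $0<t\le L$ apply \eqref{eq:green} with $\psi=\chi(\delta/t)$ and $g=\frac12|X-X(p)|^2$. Since $\Delta g=m$ and $|\nabla g|\le\delta$, the function $I(t)=\int_M\chi(\delta/t)\,d\Vol$ satisfies $mI\le tI'$. Thus $t^{-m}I(t)$ is nondecreasing. As $X$ is an immersion at $p$, we obtain
\begin{equation}\label{eq:mono}
\Vol\{\delta<t_0\}\ge c_m\,t_0^m.
\end{equation}

\subsection{A weighted identity}
Let $\beta>0$ and $\alpha=\sqrt{2\beta}$, and put
\[
\psi=\max\{e^{-\alpha\delta}-e^{-\alpha L},\,0\}.
\]
Formula \eqref{eq:green}, applied with the test function $\psi e^{\beta\rho}$ and with $g=\rho$, reads
\[
\int_Me^{\beta\rho}\big(\psi\Delta\rho+\beta\psi|\nabla\rho|^2+\langle\nabla\psi,\nabla\rho\rangle\big)\,d\Vol=0.
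\]
Almost everywhere, $|\nabla\psi|\le\alpha\psi+\alpha e^{-\alpha L}$ on $\{\delta<L\}$ and $\nabla\psi=0$ elsewhere. Using \eqref{eq:sub} and $e^{\beta\rho}\le1$ we get
\[
\int_Me^{\beta\rho}\psi\,\big(1+\beta|\nabla\rho|^2-\alpha|\nabla\rho|\big)\,d\Vol\le\alpha\Lambda e^{-\alpha L}W(h).
\]
The expression in parentheses is at least $1-\alpha^2/4\beta=1/2$. On $\{\delta<t_0\}$ we have $\rho>-3h$ and $\psi\ge e^{-\alpha t_0}-e^{-\alpha L}$. Hence \eqref{eq:mono} gives
\begin{equation}\label{eq:exp}
e^{\alpha(L-t_0)}\le1+C\alpha\,e^{3\beta h}\,h^{-m}W(h).
\end{equation}

\subsection{Choosing the weight}
Write $\kappa=\kappa(h)\ge1$ and take $\beta=\kappa/h$, so that $\alpha=\sqrt{2\kappa/h}$. Since $W(h)\le e^\kappa h^{m+1}$, the right side of \eqref{eq:exp} is at most $1+C\sqrt{\kappa h}\,e^{4\kappa}\le e^{C\kappa}$. Therefore
\[
L\le t_0+C\kappa/\alpha\le C\sqrt{h\kappa},
\]
and the lemma is proved. \qed

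\subsection{Paths of finite length}
Iterating the lemma bounds the intrinsic distance to the boundary.

\begin{theorem}\label{th:distance}
In the above setting, assume that $\int_0^1\sqrt{h^{-1}\log^+W(h)}\,dh<\infty$. Then every point of $M$ is the initial point of a divergent path of finite length. For $p\in M_0$ the length can be taken to be at most
\[
C\int_0^{|\rho(p)|}\sqrt{\kappa(h)/h}\;dh,
\]
where $C$ depends only on $m$ and $\rho$.
\end{theorem}

\begin{proof}
The last integral converges, because $\kappa(h)\le2+\log^+W(h)+(m+1)\log^+(1/h)$. Any point of $M$ can be joined to $M_0$ by a path of finite length, so let $p\in M_0$. Apply Lemma \ref{lem:main} successively with $h_j=2^{-j}|\rho(p)|$, $j\ge0$, and concatenate the paths. Since $\kappa$ is nonincreasing,
\[
\sqrt{h_j\kappa(h_j)}\le2\int_{h_{j+1}}^{h_j}\sqrt{\kappa(h)/h}\;dh.
\]
This gives the bound on the length. The image of the path therefore converges to a point of $\overline\Omega$. At this point $\rho=0$, so the path is divergent.
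\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bounded} and of the necessity of {\rm (a)}]
In the unit ball, with $\rho=(|x|^2-1)/2m$, we have $W(h)\le V(1-mh)$ for small $h$. By Theorem \ref{th:distance}, if
\begin{equation}\label{eq:conv}
\int_0^1\sqrt{\frac{\log^+V(r)}{1-r}}\,dr<\infty,
\end{equation}
then every point is joined to the sphere by a path of finite length. This proves (b)$\Rightarrow$(a).

Now let $f$ be nonconstant with $|f(z)|\le\exp\exp\varphi(|z|)$ near the sphere, and suppose that (a) fails. By \eqref{eq:jensen}, each level set satisfies
\[
\log V(r)\le\varphi\Big(\frac{1+r}2\Big)+\log\frac C{1-r}
\]
for $r$ near $1$, so \eqref{eq:conv} holds. Applying Theorem \ref{th:distance} to resolutions of the irreducible components, we see that every point of every level set is joined to the sphere by a path of finite length in that level set. This proves (c)$\Rightarrow$(a). Taking $\varphi(r)=(1-r)^{-1/2}$ gives Theorem \ref{th:bounded}.
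\end{proof}

\section{Complete hypersurfaces of least growth}\label{sec:hyper}

We prove (a)$\Rightarrow$(d). Let $\nu_i$ and $K_i$ be given by Lemma \ref{lem:seq}. We write $\langle z,p\rangle=\sum z_j\bar p_j$, and put
\[
J=33^{2n},\qquad s_i=\frac{2^{-i-1}}{J\nu_i}\qquad(i\ge1).
\]

\subsection{The labyrinth}
This is a version of the labyrinth in \cite{AGL} with explicit constants. Fix $i$ and write $s=s_i$. Choose a maximal $\frac14\sqrt s$-separated subset $P$ of the unit sphere. Comparing volumes, $P$ has at most $(81/s)^n$ points, and at most $J$ of them lie within distance $4\sqrt s$ of any one of them. So we can split $P$ into $J$ classes, each of which is $4\sqrt s$-separated.

Divide the shell $\{r_i\le|z|\le r_{i+1}\}$ into $J\nu_i$ concentric {\em layers} of width $s$, numbered outwards by $j=0,\dots,J\nu_i-1$. Assign the $J$ classes to the layers cyclically. Thus the shell consists of $\nu_i$ {\em rounds} of $J$ consecutive layers, and each round uses every class once. If a layer has middle radius $t$, then to each point $p$ of its class we attach the {\em plate}
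\[
\Pi(p,t)=\{tp+w\colon\Re\langle w,p\rangle=0,\ |w|\le\tfrac12\sqrt s\}.
\]
Since $t\ge1/2$, the plate lies in $\{t\le|z|\le t+s/4\}$. If $p'\ne p$ is in the same class, then
\begin{equation}\label{eq:sep}
\Re\langle z,p'\rangle\le t-\tfrac14|p-p'|^2+\tfrac12\sqrt s\,|p-p'|\le t-s\qquad\text{for }z\in\Pi(p,t).
\end{equation}

We claim that a path which crosses a round without meeting its plates has length at least $\frac14\sqrt s$. Suppose that a shorter path goes from $z_0$, with $|z_0|=\tau$, to the sphere of radius $\tau+Js$. Pick $p\in P$ within $\frac14\sqrt s$ of $z_0/\tau$, and let $\Pi(p,t)$ be its plate in this round. The path stays within $\frac12\sqrt s$ of $\tau p$. So its points have the form $xp+w$ with $x>0$, $\Re\langle w,p\rangle=0$ and $|w|\le\frac12\sqrt s$. At the beginning $x\le\tau<t$, and at the end $x^2\ge(t+s/2)^2-s/4>t^2$. Hence the path meets $\Pi(p,t)$, which proves the claim.

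It follows that a divergent path in $\B^n$ which meets only finitely many plates has length at least
\begin{equation}\label{eq:long}
\sum_{i\ge i_0}\tfrac14\nu_i\sqrt{s_i}=c\sum_{i\ge i_0}\sqrt{2^{-i}\nu_i}=\infty.
\end{equation}

\subsection{The function}
For a large constant $C_0$, define
\[
E_1=C_0/s_1,\qquad E_i^+=12^{J\nu_i}E_i/s_i,\qquad E_{i+1}=E_i^+/s_{i+1}.
\]
To a plate $\Pi(p,t)$ in layer $j$ of shell $i$ we associate the entire function
\[
g_\Pi(z)=\exp\Big(E+\frac{4E}{s_i}\big(\langle z,p\rangle-t\big)\Big),\qquad E=12^jE_i.
\]
We put $f=\sum_\Pi g_\Pi$. The following estimates are immediate from the definition and \eqref{eq:sep}:
\begin{enumerate}[\sf (g1)]
\item $|g_\Pi|=e^E$ on $\Pi$, and $|g_\Pi|\le1$ on the other plates of the same layer;
\item $|g_\Pi|\le e^{-E}$ on the ball $\{|z|\le t-s_i/2\}$;
\item $\log|g_\Pi|\le(2+4l)E\le\frac12\,12^lE$ on the plates of layer $j+l$ of shell $i$, for $l\ge1$;
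\item $\log|g_\Pi|\le3E/s_i\le E_i^+/4$ on $\B^n$.
\end{enumerate}
The first $i$ shells contain at most $i(81E_i)^{n+1}$ plates, which is less than $e^{E_i/4}$ if $C_0$ is large. By {\sf (g2)}, on $\{|z|\le r_{i+1}\}$ the moduli of the terms from the later shells add up to at most $\sum_{i'>i}e^{-3E_{i'}/4}\le1$. So $f$ is holomorphic on $\B^n$, and {\sf (g4)} gives
\begin{equation}\label{eq:growth}
\log\|f\|_{r_{i+1}}\le E_i^+.
\end{equation}

\subsection{Checking the properties of $f$}
Let $\Pi$ be a plate in shell $i$ with exponent $E$. By {\sf (g1)}--{\sf (g4)}, every other term from the first $i$ shells has modulus at most $e^{E/2}$ on $\Pi$. Hence
\[
|f|\ge e^E-e^{3E/4}-1\quad\text{on }\Pi.
\]
So $f$ is nonconstant, and each of its level sets meets only finitely many plates. By \eqref{eq:long}, all level sets are complete.

Since $\log(1/s_j)\le C(j+\nu_j)$, the recursion gives $\log E_i^+\le C(K_i+i^2)$. Let $r_i\le r\le r_{i+1}$. By \eqref{eq:growth}, and by \eqref{eq:jensen} with $r'=r_{i+2}$, both $\log\log\|f\|_r$ and the quantity $\log V(r)$ for a fixed level set are at most $C(K_{i+1}+i^2)$ for large $i$. This is $o(\varphi(r_i))$ by Lemma \ref{lem:seq}, so (d) holds.

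\section{Complete proper curves of least area}\label{sec:curves}

We prove (a)$\Rightarrow$(e). Let $\eps_k$ and $d_k$ be given by Lemma \ref{lem:seq}, and fix $Q$ as in Lemma \ref{lem:dom} for $B=2$.

\subsection{The disc}
For a polynomial map $P=(a,b)\colon\C\to\C^2$, put
\[
P^\sharp(z)=\big(-\overline{b(1/\bar z)},\ \overline{a(1/\bar z)}\big).
\]
On $\T$ the vector $P^\sharp$ is Hermitian orthogonal to $P$ and has the same length. Define
\[
P_0=(1,0),\qquad P_k=\sqrt{1-\eps_k^2}\;P_{k-1}+\eps_k\,z^{N_k}P_{k-1}^\sharp.
\]
By induction, $P_k$ is a polynomial of degree at most $N_k$ and $|P_k|=1$ on $\T$. Unwinding the recursion and differentiating, we find
\[
zP_l'(z)=\sum_{k\le l}\gamma_{k,l}\,\eps_kN_k\,z^{N_k}\tau_k(z),\qquad \tau_k=P_{k-1}^\sharp+\frac z{N_k}\big(P_{k-1}^\sharp\big)',
\]
where $\gamma_{k,l}=\prod_{k<j\le l}\sqrt{1-\eps_j^2}\in[\frac12,1]$. By Bernstein's inequality, Lemma \ref{lem:dom} applies to the $\tau_k$ with $b_k=\eps_kN_k$.

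It follows that $P_l$ converges locally uniformly to a nonconstant holomorphic map $F\colon\D\to\B^2$. By the maximum principle, $|P_l'|\le C\eps_kN_k$ for $|z|\le1-1/N_k$. Lemmas \ref{lem:dom} and \ref{lem:depth} now give
\begin{equation}\label{eq:F}
1-|F|\le Cd_{k-1}\ \text{ on }\{|z|\ge1-1/N_k\},\qquad |F'|\ge c\,\eps_kN_k\ \text{ on }A_k.
\end{equation}

\subsection{Bordered Riemann surfaces}
Let $\Rc$ be a bordered Riemann surface and let $n\in\{2,3\}$. By a theorem of Stout \cite{Sto} (see also \cite{Rud2}), there are inner functions $u_1,u_2,u_3$ such that $(u_1,u_2,u_3)$ is an injective immersion of $\Rc$. Put $u=u_1$ and $G=F\circ u\colon\Rc\to\B^2\subset\B^n$. We shall take
\begin{equation}\label{eq:f}
f=U\cdot(\Phi\circ G),\qquad U=\mathrm{diag}(v_1,\dots,v_n),
\end{equation}
where the $v_j$ are inner functions and $\Phi\in\Aut(\B^n)$.

Every such map sends $\Rc$ into $\B^n$ and satisfies \eqref{eq:crit}. Indeed, $\Phi$ is a diffeomorphism of the closed ball, and $1-|v_j|\le C(1-|u|)$. Since $1/N_k\le C\eps_k^2\le Cd_{k-1}$, the first estimate in \eqref{eq:crit} follows from \eqref{eq:F}. Near $b\Rc$ the matrix $U$ is uniformly invertible and $|dU|\le C|du|$. So $|df|\ge(c\,\eps_kN_k-C)|du|$ on $u^{-1}(A_k)$ for large $k$, and $\eps_kN_k\to\infty$.

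By Lemma \ref{lem:crit}, it only remains to make $f$ an immersion, injective if $n=3$.

\subsection{General position}
Consider the inner functions
\[
v=\prod_{j=1}^3\frac{u_j-a_j}{1-\bar a_ju_j},\qquad a\in\D^3.
\]
For given points $p\ne q$ of $\Rc$, each of the conditions $v(p)\ne0$, $dv(p)\ne0$ and $v(p)\ne v(q)$ holds for some $a$. For the last two, take $a_j=u_j(p)$ for one suitable $j$ and choose the other $a_j$ generically. By real analyticity, countably many such conditions hold simultaneously for almost every $a$.

The set $S=\{(p,q)\colon p\ne q,\ G(p)=G(q)\}$ is analytic, off the diagonal, of complex dimension at most one. We choose the $v_j$ successively, with pairwise disjoint zero sets, as follows. Each of $v_1$ and $v_2$ separates some pair on every irreducible component of $S$, and $dv_1\ne0$ at the countably many critical points of $G$. The set $S'$ of pairs in $S$ which are not separated by both $v_1$ and $v_2$ is then countable. If $n=3$, we let $v_3$ separate all pairs in $S'$.

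We claim that almost every $\Phi$ works. The group $\Aut(\B^n)$ is transitive on tangent vectors of a given nonzero Bergman length, and on pairs of points at a given nonzero Bergman distance. These orbits are connected real analytic hypersurfaces in $\C^n\times\C^n$. We use the following count. Suppose that a real analytic family of conditions on $\Phi$ has $d$ real parameters, and that each condition has real codimension greater than $d$. Then almost every $\Phi$ satisfies none of them.

\smallskip\noindent{\em Critical points.} In a local coordinate at $p$, write $y=\Phi(G(p))$ and $\xi=(\Phi\circ G)'(p)$. Then $f'(p)=U'(p)y+U(p)\xi$.

Suppose that $G'(p)\ne0$, so that $(y,\xi)$ runs through a hypersurface orbit. If $U(p)$ is invertible, the equation $f'(p)=0$ defines a linear subspace of real dimension $2n$. This is a condition of codimension at least $2n-1>2$ on $\Phi$. At the finitely many points where $U(p)$ is singular we still have $U(p)\ne0$, so the condition has positive codimension. If $G'(p)=0$, then $f'(p)=0$ forces $y_1=0$, again a condition of positive codimension, and there are only countably many such points.

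\smallskip\noindent{\em Double points for $n=3$.} Let $p\ne q$, and write $y=\Phi(G(p))$ and $\tilde y=\Phi(G(q))$. The equation $f(p)=f(q)$ reads $U(p)y=U(q)\tilde y$.

Suppose that $(p,q)\notin S$. This linear system in $(y,\tilde y)$ has rank $3$, unless $p$ and $q$ are zeros of the same $v_j$. So it is a condition of codimension at least $5>4$ on $\Phi$. For the finitely many exceptional pairs the system is nontrivial, and the codimension is positive. If $(p,q)\in S\setminus S'$, then $y=\tilde y$ and the equation forces $y_1=y_2=0$. This has codimension $4$, while $S$ has real dimension at most $2$. For the countably many pairs in $S'$ it forces $y_3=0$.

\smallskip
This proves the claim, and with it (e).

\section{Complete proper minimal discs in the ball of $\R^3$}\label{sec:minimal}

We prove (a)$\Rightarrow$(f). Let $\eps_k$ and $d_k$ be given by Lemma \ref{lem:seq}, and put $\eps_0=\eps_1$.

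\subsection{Spinors}
For $v,v'\in\C^2$ define the symmetric product
\[
v\cdot v'=\big(v_1v_1'-v_2v_2',\ i(v_1v_1'+v_2v_2'),\ v_1v_2'+v_2v_1'\big)\in\C^3.
\]
The real and imaginary parts of $v\cdot v$ are orthogonal and have length $|v|^2$. So if $w\colon\D\to\C^2$ is holomorphic, then $X=\Re\int w\cdot w\,dz$ is conformal and harmonic, with $|dX|=|w|^2|dz|$. It is a minimal immersion if $w$ has no zeros.

For a unit vector $s\in\C^2$, put $\mathbf n(s)=\Re(s\cdot s)\times\Im(s\cdot s)$. The map $\mathbf n\colon S^3\to S^2$ is the Hopf fibration. In this section $\langle\cdot,\cdot\rangle$ is the complex bilinear extension of the inner product of $\R^3$. Since $\langle s\cdot s,\mathbf n(s)\rangle=0$, splitting $v$ and $v'$ along $s$ and $s^\perp$ gives
\begin{equation}\label{eq:normal}
|\langle v\cdot v',\mathbf n(s)\rangle|\le C\big(|\det(v,s)|\,|v'|+|v|\,|\det(v',s)|\big).
\end{equation}

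We also need an estimate for primitives. Let $g\colon\T\to\C^3$ have spectrum in $[N/2,4N]$, and let $G$ be its primitive in $t$ with mean zero. Fix a Schwartz function $H$ on $\R$ whose Fourier transform equals $1/(i\xi)$ on $[\frac12,4]$. Then $G(t)=N^{-1}\int g(t-x/N)H(x)\,dx$. Hence, for any smooth $\mathbf n\colon\T\to S^2$,
\begin{equation}\label{eq:prim}
\|G\|\le\frac{C\|g\|}N,\qquad \|\langle G,\mathbf n\rangle\|\le\frac{C\|\langle g,\mathbf n\rangle\|}N+\frac{C\|g\|\,\|\dot{\mathbf n}\|}{N^2},
\end{equation}
where $\|\cdot\|$ is the maximum norm on $\T$.

\subsection{The induction}
Fix a unit vector $s_0\in\C^2$, and put $w_0=0$ and $X_0=\sqrt{1-d_0}\;\mathbf n(s_0)$. We shall construct polynomial maps $w_k\colon\C\to\C^2$ of degree at most $3N_k/2$ and smooth maps $s_k\colon\T\to S^3$. Setting
\[
X_k=X_0+\Re\int_0^zw_k\cdot w_k\,dz,
\]
we require the following on $\T$:
\begin{enumerate}[\sf (H1)]
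\item $1-|X_k|^2=d_kD_k$ with $\frac12\le D_k\le2$;
\item $|w_k|\le3\sqrt{\eps_kN_k}$;
\item $\mathbf n(s_k)=X_k/|X_k|$ and $|\dot s_k|\le\Gamma\eps_kN_k$;
\item $|\det(w_k,s_k)|\le\Gamma\eps_k\sqrt{\eps_kN_k}$.
\end{enumerate}
Here $\Gamma$ is an absolute constant, and $Q$ will be chosen large in terms of $\Gamma$. The conditions hold for $k=0$. Condition {\sf (H4)} says that the tangent plane is almost orthogonal to the position vector wherever $w_k$ is large. It is what keeps the radial errors of second order.

Let $k\ge1$ and assume {\sf (H1)}--{\sf (H4)} for $k-1$. Write $N=N_k$, $\eps=\eps_k$, $w=w_{k-1}$, $s=s_{k-1}$, $D=D_{k-1}$ and $\mathbf n=\mathbf n(s)$. Below, $O(\cdot)$ has constants depending only on $\Gamma$. The function $D$ is a trigonometric polynomial of degree at most $8N_{k-1}$. So by Bernstein's inequality and the inductive hypothesis,
\[
\dot D=O(N/Q),\quad \dot s=O(\eps N/Q),\quad w=O\big(\sqrt{\eps N/Q}\big),\quad \det(w,s)=O\big(\eps\sqrt{\eps N/Q}\big).
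\]

Fix a Schwartz function $H_0\ge0$ with integral $1$ whose Fourier transform is supported in $[-\frac12,\frac12]$, and put
\[
\sigma_k(t)=\sigma(t)=\int\big(\sqrt{\eps D}\,s\big)(t-x/N)\,H_0(x)\,dx.
\]
This is a trigonometric polynomial of degree at most $N/2$, and
\begin{equation}\label{eq:sigma}
\begin{gathered}
|\sigma|\le\sqrt{2\eps},\qquad \dot\sigma=O(\sqrt\eps\,N/Q),\\
\sigma-\sqrt{\eps D}\,s=O(\sqrt\eps/Q),\qquad \det(\sigma,s)=O(\eps^{3/2}/Q).
\end{gathered}
\end{equation}
The last estimate holds because $\det(s(t-x/N),s(t))=O(\eps|x|/Q)$. Define
\begin{equation}\label{eq:wk}
w_k^*=w+\sqrt{2N}\,z^N\sigma,\qquad w_k=w_k^*+c_k.
\end{equation}
For now, $c_k\in\C^2$ is any constant with $|c_k|\le\eps^2/N$. Condition {\sf (H2)} holds for large $Q$.

\subsection{Checking the inductive step}
On $\T$ put
\[
g=iz\,(w_k^*\cdot w_k^*-w\cdot w)=2iNz^{2N+1}\sigma\cdot\sigma+2i\sqrt{2N}\,z^{N+1}\sigma\cdot w.
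\]
Its spectrum lies in $[N/2,4N]$, and $g=O(\eps N)$. Let $G$ be its primitive with mean zero. The constant $c_k$ contributes $O(|c_k|\sqrt{\eps N})$ to $X_k$, so
\[
Y:=X_k-X_{k-1}=\Re G+O(\eps^2/\sqrt Q).
\]

By \eqref{eq:normal} and \eqref{eq:sigma}, $\langle g,\mathbf n\rangle=O(\eps^2N/\sqrt Q)$. Also $\dot{\mathbf n}=O(\eps N/Q)$. So \eqref{eq:prim} gives
\[
\langle Y,\mathbf n\rangle=O(\eps^2/\sqrt Q).
\]
Next, $g-\frac d{dt}(z^{2N+1}\sigma\cdot\sigma)$ has spectrum in $[N/2,4N]$ and is $O(\eps N/\sqrt Q)$. By \eqref{eq:prim} and \eqref{eq:sigma},
\[
G=\eps D\,z^{2N+1}s\cdot s+O(\eps/\sqrt Q),\qquad\text{hence}\qquad |Y|=\eps D+O(\eps/\sqrt Q).
\]
For large $Q$ we conclude that $|Y|\le3\eps$ and
\[
|X_k|^2=|X_{k-1}|^2+\eps^2(D^2+\eta),\qquad |\eta|\le\tfrac14.
\]

Put $\lambda=\eps^2/d_{k-1}\le\frac1{10}$. Then $d_k=(1-\lambda)d_{k-1}$, and
\[
D_k=\frac{D-\lambda D^2-\lambda\eta}{1-\lambda}.
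\]
For fixed $\eta$, the right side increases with $D\in[\frac12,2]$. It is at least $\frac12$ at $D=\frac12$, and at most $2$ at $D=2$. This proves {\sf (H1)}.

Let $s_k$ be the point of the circle $\mathbf n^{-1}(X_k/|X_k|)$ nearest to $s$. Since $|Y|\le3\eps\le0.03$ and $|X_{k-1}|\ge0.99$, this point is a smooth function of $(s,X_k)$. With an absolute constant $C_1$ we have
\[
|s_k-s|\le C_1\eps,\qquad |\dot s_k|\le C_1\big(|\dot s|+|\dot X_k|\big).
\]
As $|\dot X_k|=|w_k|^2\le9\eps N$, we get $|\dot s_k|\le\big(9C_1+O(1/Q)\big)\eps N$. Finally, by \eqref{eq:sigma} and \eqref{eq:wk},
\begin{align*}
|\det(w_k,s_k)|&\le|\det(w_k,s)|+C_1\eps|w_k|\\
&\le\big(1+3C_1+O(1/\sqrt Q)\big)\,\eps\sqrt{\eps N}.
\end{align*}
So {\sf (H3)} and {\sf (H4)} hold with $\Gamma=10C_1+2$ and $Q$ large. This closes the induction.

\subsection{The limit surface}
By \eqref{eq:sigma}, and after increasing $Q$, Lemma \ref{lem:dom} applies with $\tau_k=\sigma_k/\sqrt{\eps_k}$ and $b_k=\sqrt{2\eps_kN_k}$. We have $w_l=\sum_{k\le l}(T_k+c_k)$ and $\sum_k|c_k|\le b_1/1000$. Hence $w_l$ converges locally uniformly to a holomorphic map $w_\infty$, and $X_l$ converges to a conformal harmonic map $X$. Moreover,
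\[
|w_l|\le3b_k\ \text{ for }|z|\le1-1/N_k,\qquad |w_\infty|\ge b_k/100\ \text{ on }A_k.
\]
Since $|dX_l|=|w_l|^2|dz|$ and $b_k^2=2\eps_kN_k$, Lemma \ref{lem:depth} and {\sf (H1)} show that $X$ satisfies \eqref{eq:crit} with $u(z)=z$. By the maximum principle, $X$ maps $\D$ into the open unit ball.

It remains to choose the $c_k$ so that $w_\infty$ has no zeros. Let $\Delta_j=\{|z|\le1-1/j\}$ for $j\ge2$, and put $\zeta_k=\eps_k^2/N_k$. The derivatives of the maps $w_k^*$ are bounded on $\Delta_j$, independently of $k$ and of all choices. So for $\gamma\le1$, the $\gamma$-neighborhood of $-w_k^*(\Delta_j)$ in $\C^2$ has volume at most $C_j\gamma^2$. The ball of radius $\zeta_k$ has volume $c\,\zeta_k^4$. Hence there is $a_j>0$ such that, for any $k$, some admissible choice of $c_k$ gives
\[
|w_k|\ge a_j\zeta_k^2\quad\text{on }\Delta_j.
\]
The numbers $\zeta_k$ decay at most exponentially in $k$, whereas $\sum_{i>k}|T_i|$ decays doubly exponentially on $\Delta_j$. So we can fix in advance indices $l_2<l_3<\cdots$ such that, for each $j$,
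\[
\max_{\Delta_j}\sum_{i>l_j}|T_i|+\sum_{i>j}\zeta_{l_i}<a_j\zeta_{l_j}^2.
\]
Make the above choice of $c_k$ for $\Delta_j$ when $k=l_j$, and take $c_k=0$ for all other $k$. Then $w_\infty$ has no zeros on any $\Delta_j$, so $X$ is a conformal minimal immersion. By Lemma \ref{lem:crit} it is complete and proper in the unit ball, and $\log V(r)=o(\varphi(r))$.

This proves (f) and completes the proof of Theorem \ref{th:main}.

\end{document}
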